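\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\HD}{HD}

\begin{document}

\title[Minimizers with linear growth]{Minimizers of $\mu$-elliptic integrals with linear growth are Sobolev up to the sharp threshold $\mu=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every local $BV$-minimizer of an autonomous $\mu$-elliptic integral with linear growth belongs to $W^{1,1}_{\loc}$ if $\mu\leq 3$. This holds for vector-valued maps, in all dimensions, with no boundedness assumption. For $\mu\geq3$, the singular set is negligible for the Hausdorff measure of dimension $n-2/(\mu-1)$. Both results are optimal: for each $\mu>3$, the standard rotationally symmetric integrand has bounded scalar minimizers with jumps, a Cantor part, and a singular set of exactly this dimension. The positive results also hold for symmetric gradients.
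\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1979, Giaquinta, Modica and Sou\v{c}ek \cite{GMS} studied convex variational integrals with linear growth in the space $BV$. They observed that minimizers may jump inside the domain when the integrand depends on the position and its ellipticity decays fast enough.

Here we consider integrands that do not depend on the position. We determine the exact rate of decay at which such singularities appear, and the largest dimension that the singular set can have beyond this rate. The main tool is a covering lemma that Matheus, Palis and Yoccoz \cite{MPY} used for another purpose, the study of non-uniformly hyperbolic horseshoes.

We describe the setting and the earlier work before giving the statements (Theorems \ref{t.A}, \ref{t.B} and \ref{t.C}).

\subsection{Variational integrals with linear growth}

Fix integers $n\geq2$, $N\geq1$ and an open set $\Omega\subset\R^n$. Given $\mu>1$, we call $F\in C^2(\R^{N\times n})$ a \emph{$\mu$-elliptic integrand} if there are $0<\lambda\leq\Lambda$ such that
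\begin{equation}\label{e.growth}
\lambda|z|-\Lambda\leq F(z)\leq\Lambda(1+|z|)
\end{equation}
and
\begin{equation}\label{e.elliptic}
\lambda\frac{|\xi|^2}{(1+|z|)^{\mu}}\leq D^2F(z)[\xi,\xi]\leq\Lambda\frac{|\xi|^2}{1+|z|}
\end{equation}
for all $z,\xi\in\R^{N\times n}$. The condition gets weaker as $\mu$ grows. The integrand $\sqrt{1+|z|^2}$ is $3$-elliptic, and the standard model for general $\mu$ is
\begin{equation}\label{e.model}
F_\mu(z):=\int_0^{|z|}\int_0^s(1+r^2)^{-\mu/2}\,dr\,ds .
\end{equation}

For $v\in BV_{\loc}(\Omega;\R^N)$, write $Dv=\nabla v\,\cL^n+D^sv$ for the Lebesgue decomposition of the derivative. The energy of $v$ in an open set $U\Subset\Omega$ is
$$\cF(v,U):=\int_UF(\nabla v)\,dx+\int_UF^\infty\Big(\frac{dD^sv}{d|D^sv|}\Big)\,d|D^sv|,$$
where $F^\infty(z):=\lim_{R\to\infty}F(Rz)/R$. We say that $u\in BV_{\loc}(\Omega;\R^N)$ is a \emph{local minimizer} if $\cF(u,U)\leq\cF(v,U)$ whenever $v-u$ has compact support in $U$. Its \emph{singular set} $\Sigma(u)$ consists of the points of $\Omega$ that have no neighborhood where $u$ agrees almost everywhere with a $C^1$ map.

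The singular set is relatively closed. It has Lebesgue measure zero, by the following special case of a theorem of Anzellotti and Giaquinta.

\begin{theorem}[\cite{AG}]\label{t.AG}
Let $u$ be a local minimizer for a $\mu$-elliptic integrand. If $x_0\in\Omega$ and $z\in\R^{N\times n}$ satisfy
\begin{equation}\label{e.AG}
\lim_{r\to0}r^{-n}\,|Du-z\,\cL^n|(B_r(x_0))=0,
\end{equation}
then $u$ is $C^{1,\alpha}$ near $x_0$ for all $\alpha<1$.
\end{theorem}

This theorem leaves two basic questions unanswered.

The first is to decide for which $\mu$ one always has $D^su=0$. Bildhauer \cite{Bi02} obtained a Sobolev minimizer for $\mu\leq3$ under an \emph{a priori $L^\infty$ bound}, and Beck and Schmidt \cite{BS} proved that all \emph{bounded} minimizers are Sobolev in this range. Boundedness follows from a maximum principle for scalar or rotationally symmetric problems, but general systems have no such principle. Without it, the results known to us require $\mu$ to lie below a threshold that tends to $1$ as $n\to\infty$, such as $\mu<1+2/n$: see \cite{BF, Bi03}, and \cite{Gm} for symmetric gradients. In the other direction, the examples showing that $\mu=3$ cannot be exceeded (\cite{GMS} and \cite[Section 4.4]{Bi03}) use integrands $F(x,z)$ that depend on $x$. To our knowledge, the autonomous case $\mu>3$ was open.

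The second is to estimate the Hausdorff dimension $\HD(\Sigma(u))$. The bounds that we know of, such as those of \cite{Gm, FPS}, are consequences of Sobolev regularity and are confined to small values of $\mu$. We know of no earlier proof that $\HD(\Sigma(u))<n$ for $\mu>3$.

\subsection{Statement of the main theorems}

We answer both questions. The threshold for Sobolev regularity does not depend on the dimension, and boundedness plays no role in it.

\begin{theorem}\label{t.A}
If $F$ is $\mu$-elliptic with $\mu\leq3$, then every local minimizer belongs to $W^{1,1}_{\loc}(\Omega;\R^N)$.
\end{theorem}

This is a consequence of the borderline case of a general estimate.

\begin{theorem}\label{t.B}
If $F$ is $\mu$-elliptic with $\mu\geq3$, then every local minimizer $u$ satisfies
$$\cH^{\,n-\frac{2}{\mu-1}}(\Sigma(u))=0 .$$
\end{theorem}

Neither the threshold nor the dimension can be improved, even for scalar problems in the plane.

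\begin{theorem}\label{t.C}
Let $\mu>3$, $n\geq2$ and $N\geq1$. Let $F(z)=f(|z|)$ be a $\mu$-elliptic integrand with $f''(t)\leq\Lambda t^{-\mu}$ for $t\geq1$, for instance $F=F_\mu$. Then there is a bounded local minimizer $u$ on a box of $\R^n$ such that
$$\HD(\Sigma(u))=n-\frac{2}{\mu-1}$$
and both the jump part and the Cantor part of $Du$ are non-zero.
\end{theorem}

\begin{remark}
Theorem \ref{t.A} removes the boundedness assumption from the uniqueness theorem of \cite{BS}. Let $\Omega$ be a bounded connected Lipschitz domain with outer normal $\nu_\Omega$. Suppose that $u_1$ and $u_2$ minimize the relaxed Dirichlet functional
$$\cF(v,\Omega)+\int_{\partial\Omega}F^\infty\big((u_0-v)\otimes\nu_\Omega\big)\,d\cH^{n-1}.$$
Comparison with $(u_1+u_2)/2$ gives $\nabla u_1=\nabla u_2$ almost everywhere, because $F$ is strictly convex. If $\mu\leq3$, there are no singular parts, so $u_1-u_2$ is constant.
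\end{remark}

\begin{remark}\label{r.small}
The conclusion of Theorem \ref{t.B} also holds for $2<\mu<3$ (see Subsection \ref{ss.small}). In particular, $\HD(\Sigma(u))\leq n-2$ when $\mu\leq2$. We do not claim that the dimension bound is optimal for $\mu\leq3$. Nor do we prove any higher integrability of $\nabla u$.
\end{remark}

\begin{remark}
Appendix \ref{a.BD} extends Theorems \ref{t.A} and \ref{t.B} to integrands of the symmetric gradient. In that setting, the absence of a singular part was known for $\mu<1+2/n$ by \cite{Gm}, and for bounded minimizers with $\mu\leq 3$ by \cite{BEG}.
\end{remark}

\subsection{Outline of the proofs}

Earlier proofs of Sobolev regularity pass through higher integrability of the gradient. This is the step where the dimension $n$, or a bound on $u$, enters. We avoid it, and estimate instead the size of the set where $\nabla u$ is infinite.

Comparing $u$ with two opposite deformations of itself shows that the truncations of $\nabla u$ lie in $W^{1,2}_{\loc}$. Such comparisons appear in the work of Savar\'e \cite{Sa} and of Chambolle and {\L}asica \cite{CL}, and the resulting estimate is a relative of Seregin's differentiability theorem for the stress (see \cite{FS, Bi03}). Next, a Caccioppoli inequality shows that $u$ is regular wherever $\nabla u$ has a finite approximate limit. Criteria of this kind, in terms of the stress, are used in \cite{FS, Bi03}. So, apart from a set of dimension at most $n-2$, the singular set lies in the set $\Sigma_\infty$ where $|\nabla u|$ tends approximately to infinity.

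For each $L$, we enclose $\Sigma_\infty$ in a set that is essentially $\{|\nabla u|>L\}$. We know nothing about its shape. We only know that its volume is $o(L^{-1})$ and that its perimeter is $o(L^{(\mu-3)/2})$. Matheus, Palis and Yoccoz met the same difficulty with the images of a disk under a composition of folding maps, where only the derivative and the Jacobian are under control. Their solution \cite[Lemma 3.2]{MPY} is to cover the set by the dyadic squares in which it first reaches a fixed density, and to interpolate between a bound by the length of the boundary and a bound by the area. In $\R^n$ this gives
$$\cH^{n-s}_\infty\leq C\,(\text{perimeter})^{s}\,(\text{volume})^{1-s},\qquad 0<s\leq1,$$
whose endpoint $s=1$ is Gustin's boxing inequality \cite{Gu}. The powers of $L$ cancel precisely when $s=2/(\mu-1)$. For $\mu=3$ we get $\cH^{n-1}(\Sigma_\infty)=0$, and the derivative of a $BV$ map cannot charge such a set.

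For Theorem \ref{t.C}, we build a subsolution that leaves a hyperplane with infinite slope. We then choose boundary values so steep that this barrier can be placed at every point of a Cantor set. The scheme of combining Cantor-type boundary values with barriers follows Mooney's examples for the Monge--Amp\`ere equation \cite{Mo}.

\subsection{Organization of the paper}

Section \ref{s.prelim} reduces the study of $\Sigma(u)$ to that of $\Sigma_\infty$. Section \ref{s.dim} contains the covering lemma and the proofs of Theorems \ref{t.A} and \ref{t.B}. Theorem \ref{t.C} is proved in Section \ref{s.examples}, and symmetric gradients are treated in Appendix \ref{a.BD}.

\section{Preliminaries}\label{s.prelim}

In this section and the next, $F$ is $\mu$-elliptic and $u$ is a local minimizer. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on the truncation level $L$.

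\subsection{Standard facts}

Since $F$ is convex with linear growth, $DF$ is bounded, and $F^\infty$ is convex and positively $1$-homogeneous. A measurable map $h$ has \emph{approximate limit} $a$ at $x$ if $\{|h-a|>\varepsilon\}$ has density zero at $x$ for each $\varepsilon>0$. The \emph{Hausdorff content} $\cH^d_\infty(X)$ is the infimum of $\sum_i\operatorname{diam}(X_i)^d$ over all countable covers of $X$. It has the same null sets as $\cH^d$. We write $P(E,Q)$ for the perimeter of $E$ in the interior of $Q$.

Besides the Sobolev--Poincar\'e inequality and the coarea formula in $BV$, we use the following facts.
\begin{itemize}
\item[(F1)] If $v\in BV_{\loc}$, then $|Dv|$ vanishes on $\cH^{n-1}$-null sets \cite[Lemma 3.76]{AFP}.
\item[(F2)] If $Q$ is a cube and $|E\cap Q|\leq|Q|/2$, then $|E\cap Q|^{(n-1)/n}\leq C(n)P(E,Q)$ \cite[Chapter 3]{AFP}.
\item[(F3)] A function in $W^{1,2}_{\loc}$ has a finite approximate limit outside a set of Hausdorff dimension at most $n-2$ \cite[Sections 4.7 and 4.8]{EG}.
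\item[(F4)] On a box $U$, the functional $\cF(\cdot,U)$ is lower semicontinuous for $L^1$ convergence. Each $v\in BV(U)$ is the $L^1$ limit of maps $v_k\in W^{1,1}(U)$ with $\cF(v_k,U)\to\cF(v,U)$ \cite[Theorem 5.47]{AFP}.
\end{itemize}

\subsection{Differentiability of the truncated gradient}

The \emph{convexity defect} of $F$ is
$$\Delta(z,w):=\tfrac12F(z)+\tfrac12F(w)-F\big(\tfrac{z+w}{2}\big)\geq0 .$$

\begin{lemma}\label{l.defect}
If $L\geq1$ and $\min\{|z|,|w|\}\leq2L$, then
$$\Delta(z,w)\geq c\,L^{-\mu}\min\{|z-w|,L\}^2 .$$
\end{lemma}

\begin{proof}
Assume that $|z|\leq2L$, and write $w=z+\rho\omega$ with $|\omega|=1$. By Taylor's formula,
$$\Delta(z,w)=\frac12\int_0^\rho\min\{r,\rho-r\}\,D^2F(z+r\omega)[\omega,\omega]\,dr .$$
We keep only the range $r\leq\frac12\min\{\rho,L\}$. There the minimum equals $r$ and $1+|z+r\omega|\leq4L$, so the claim follows from \eqref{e.elliptic}.
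\end{proof}

\begin{lemma}\label{l.inner}
Let $Q\Subset\Omega$ be an open cube and $e$ a unit vector. For all small $t$,
$$\int_Q\Delta\big(\nabla u(x+te),\nabla u(x-te)\big)\,dx\leq Ct^2 .$$
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(\Omega)$ equal to $1$ near $\overline Q$, and an open set $U\Subset\Omega$ containing its support. For small $t$, the map $\Phi_t(x):=x+t\eta(x)e$ is a diffeomorphism of $\R^n$ that equals the identity outside the support of $\eta$. Put
$$u_t:=u\circ\Phi_t,\qquad A_t(y):=D\Phi_t\big(\Phi_t^{-1}(y)\big).$$
The measure $Du_t$ is the push-forward of $(\det A_t)^{-1}(Du)A_t$ by $\Phi_t^{-1}$. This is the chain rule for smooth $u$, and the general case follows by mollification. Hence, with $\xi:=dD^su/d|D^su|$,
\begin{equation}\label{e.change}
\cF(u_t,U)=\int_U\frac{F(\nabla u\,A_t)}{\det A_t}\,dy+\int_U\frac{F^\infty(\xi A_t)}{\det A_t}\,d|D^su| .
\end{equation}

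Fix $y$ and $z$, and let $G(t):=F(zA_t(y))/\det A_t(y)$. We have $A_0=I$, and the first two $t$-derivatives of $A_t$ are uniformly bounded. In particular, $|zA_t|\geq|z|/2$ for small $t$. By \eqref{e.growth}, the boundedness of $DF$ and the upper bound in \eqref{e.elliptic},
$$|G''(t)|\leq C\big(|F(zA_t)|+|z|\,|DF(zA_t)|+|z|^2\,|D^2F(zA_t)|\big)\leq C(1+|z|).$$
Thus $G(t)+G(-t)-2G(0)\leq Ct^2(1+|z|)$. Replacing $z$ by $Rz$, dividing by $R$ and letting $R\to\infty$, we get the same inequality for $F^\infty$, with $Ct^2|z|$ on the right. Now \eqref{e.change} gives
\begin{equation}\label{e.second}
\cF(u_t,U)+\cF(u_{-t},U)\leq2\cF(u,U)+Ct^2 .
\end{equation}

The map $(u_t+u_{-t})/2$ differs from $u$ only on the support of $\eta$. By minimality, and by the convexity of $F^\infty$ for the singular parts,
\begin{align*}
\cF(u,U)&\leq\cF\Big(\frac{u_t+u_{-t}}2,U\Big)\\
&\leq\frac{\cF(u_t,U)+\cF(u_{-t},U)}2-\int_U\Delta(\nabla u_t,\nabla u_{-t})\,dx .
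\end{align*}
Since $u_{\pm t}(x)=u(x\pm te)$ on $Q$, the lemma follows from \eqref{e.second}.
\end{proof}

\begin{proposition}\label{p.trunc}
Let $\chi:\R^{N\times n}\to\R$ be $1$-Lipschitz and constant on $\{|z|\geq2\}$. Let $Q\Subset\Omega$ be an open cube and $L\geq1$. Then $\phi:=\chi(\nabla u/L)$ belongs to $W^{1,2}(Q)$, and
$$\int_Q|\nabla\phi|^2\,dx\leq CL^{\mu-2}.$$
\end{proposition}

\begin{proof}
The oscillation of $\chi$ is at most $4$, and $\chi(z/L)=\chi(w/L)$ when $|z|,|w|\geq2L$. So Lemma \ref{l.defect} gives, for all $z$ and $w$,
$$|\chi(z/L)-\chi(w/L)|^2\leq CL^{\mu-2}\Delta(z,w).$$
By Lemma \ref{l.inner}, the difference quotients $(\phi(x+te)-\phi(x-te))/2t$ have squared $L^2(Q)$ norm at most $CL^{\mu-2}$. They converge to $\partial_e\phi$ as distributions when $t\to0$.
\end{proof}

\subsection{A criterion for regular points}

Proposition \ref{p.trunc} sees neither $D^su$ nor the concentration of $\nabla u$ on small sets. The next statement shows that nothing is lost by this.

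\begin{proposition}\label{p.criterion}
If $\nabla u$ has an approximate limit $z\in\R^{N\times n}$ at $x_0$, then \eqref{e.AG} holds.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $z$. Write $B_r=B_r(x_0)$, $\sigma:=DF(\nabla u)$, $\sigma_0:=DF(z)$ and $\xi:=dD^su/d|D^su|$. Since $DF$ is bounded and continuous,
$$\varepsilon(r):=\Big(\frac1{|B_r|}\int_{B_r}|\sigma-\sigma_0|^n\,dx\Big)^{1/n}\longrightarrow0\qquad(r\to0).$$
Define
\begin{align*}
m(r)&:=\frac{|Du-z\,\cL^n|(B_r)}{|B_r|},\\
q(r)&:=\frac1{|B_r|}\Big(\int_{B_r}\min\{|\nabla u-z|,|\nabla u-z|^2\}\,dx+|D^su|(B_r)\Big).
\end{align*}
By the Cauchy--Schwarz inequality, $m\leq q+\sqrt q$.

Take $\eta\in C_c^\infty(B_r)$ with $0\leq\eta\leq1$, $\eta=1$ on $B_{r/2}$ and $|\nabla\eta|\leq4/r$. By the Sobolev--Poincar\'e inequality, there is an affine map $\ell$ with $\nabla\ell=z$ and
\begin{equation}\label{e.SP}
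\|u-\ell\|_{L^{n/(n-1)}(B_r)}\leq C\,|Du-z\,\cL^n|(B_r).
\end{equation}
Let $\Xi:=\eta(\nabla u-z)+(u-\ell)\otimes\nabla\eta$. For $0<t<1$, the competitor $u-t\eta(u-\ell)$ has derivative $(\nabla u-t\Xi)\cL^n+(1-t\eta)D^su$. Differentiating its energy at $t=0^+$, we obtain
$$\int\sigma\cdot\Xi\,dx+\int\eta\,F^\infty(\xi)\,d|D^su|\leq0 .$$
Since $\eta(u-\ell)$ has compact support, its derivative has zero integral. Hence
$$\int\sigma_0\cdot\Xi\,dx+\int\eta\,\sigma_0\cdot\xi\,d|D^su|=0 .$$
Subtracting the two relations gives
\begin{multline}\label{e.Cacc}
\int\eta\,(\sigma-\sigma_0)\cdot(\nabla u-z)\,dx+\int\eta\,\big(F^\infty(\xi)-\sigma_0\cdot\xi\big)\,d|D^su|\\
\leq\frac4r\int_{B_r}|\sigma-\sigma_0|\,|u-\ell|\,dx .
\end{multline}

For $|\omega|=1$, the function $\rho\mapsto(DF(z+\rho\omega)-\sigma_0)\cdot\omega$ is increasing. It is at least $c\min\{\rho,1\}$ by \eqref{e.elliptic}, and it tends to $F^\infty(\omega)-\sigma_0\cdot\omega$ as $\rho\to\infty$. So the left side of \eqref{e.Cacc} is at least $c\,|B_{r/2}|\,q(r/2)$. By H\"older's inequality and \eqref{e.SP}, the right side is at most $C\varepsilon(r)\,|B_r|\,m(r)$. Therefore $q(r/2)\leq C\varepsilon(r)m(r)$, and for small $r$,
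$$m(r/2)\leq C\varepsilon(r)m(r)+\sqrt{C\varepsilon(r)m(r)}\leq\tfrac12m(r)+C\varepsilon(r).$$
It follows that $m(2^{-k}r_0)\to0$ for some $r_0>0$. Since $m(r')\leq2^nm(r)$ for $r/2\leq r'\leq r$, we conclude that $m(r)\to0$.
\end{proof}

\subsection{The exceptional set}

Let
$$\Sigma_\infty:=\big\{x\in\Omega:\ \{|\nabla u|\leq L\}\text{ has density zero at }x\text{ for every }L\big\}.$$

\begin{proposition}\label{p.reduction}
There is a set $\Sigma_0$ with $\HD(\Sigma_0)\leq n-2$ such that \eqref{e.AG} holds, for some $z$, at every point of $\Omega\setminus(\Sigma_0\cup\Sigma_\infty)$. In particular, $\Sigma(u)\subset\Sigma_0\cup\Sigma_\infty$.
\end{proposition}

\begin{proof}
For integers $k\geq1$, let $\psi_k(z):=\min\{1,(2-|z|/k)_+\}$. The function $\psi_k(z)$ and the entries of $\psi_k(z)z$ are Lipschitz and vanish for $|z|\geq2k$. By Proposition \ref{p.trunc} with $L=k$, the maps $\psi_k(\nabla u)$ and $\psi_k(\nabla u)\nabla u$ belong to $W^{1,2}_{\loc}$. By (F3), outside a set $\Sigma_0$ of dimension at most $n-2$ they have approximate limits $a_k(x)$ and $b_k(x)$ for all $k$.

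Let $x\notin\Sigma_0$. If $a_k(x)=0$ for all $k$, then $x\in\Sigma_\infty$. If $a_k(x)>0$ for some $k$, then $\nabla u$ has approximate limit $b_k(x)/a_k(x)$ at $x$, and Proposition \ref{p.criterion} applies. The last assertion follows from Theorem \ref{t.AG}.
\end{proof}

\section{The Hausdorff dimension of the singular set}\label{s.dim}

In view of Proposition \ref{p.reduction}, what remains is the following estimate.

\begin{theorem}\label{t.infty}
Let $\mu\geq3$ and $s:=2/(\mu-1)$. Then $\cH^{n-s}(\Sigma_\infty)=0$.
\end{theorem}

\subsection{Sets with controlled perimeter and volume}

The following lemma is \cite[Lemma 3.2]{MPY}, written in $\R^n$ and for sets of finite perimeter in place of images of a disk. The proof follows theirs.

\begin{lemma}\label{l.content}
Let $Q_0$ be a cube, and let $E\subset Q_0$ satisfy $|E|\leq2^{-n-1}|Q_0|$ and $P(E,Q_0)<\infty$. Let $E^1$ be the set of interior points of $Q_0$ where $E$ has density one. Then, for $0<s\leq1$,
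$$\cH^{n-s}_\infty(E^1)\leq C(n)\,P(E,Q_0)^s\,|E|^{1-s}.$$
\end{lemma}

\begin{proof}
Consider the half-open dyadic subcubes $Q$ of $Q_0$ with $|E\cap Q|>2^{-n-1}|Q|$. Let $(Q_i)$ be the maximal ones, and $r_i$ their side lengths. They are disjoint and they cover $E^1$. None of them is $Q_0$, so each has a parent in which the density of $E$ is at most $2^{-n-1}$. Therefore
$$2^{-n-1}|Q_i|<|E\cap Q_i|\leq\tfrac12|Q_i| .$$
The first inequality gives $\sum_ir_i^n\leq2^{n+1}|E|$. The two together, with (F2), give $r_i^{n-1}\leq CP(E,Q_i)$, so that $\sum_ir_i^{n-1}\leq CP(E,Q_0)$. By H\"older's inequality,
$$\sum_ir_i^{n-s}\leq\Big(\sum_ir_i^{n-1}\Big)^{s}\Big(\sum_ir_i^{n}\Big)^{1-s}\leq CP(E,Q_0)^s|E|^{1-s}. \qedhere$$
\end{proof}

\subsection{Application of Lemma \ref{l.content} to the superlevel sets of the gradient}

Fix an open cube $Q\Subset\Omega$. For $L\geq1$, put
$$\phi_L:=\min\big\{1,(|\nabla u|/L-1)_+\big\},\qquad V_L:=\big|\{x\in Q:|\nabla u(x)|>L\}\big| .$$
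Proposition \ref{p.trunc} and the integrability of $\nabla u$ on $Q$ give
\begin{equation}\label{e.two}
\int_Q|\nabla\phi_L|^2\,dx\leq CL^{\mu-2}\qquad\text{and}\qquad\lim_{L\to\infty}LV_L=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.infty}]
The gradient of $\phi_L$ vanishes almost everywhere on $\{\phi_L=0\}=\{|\nabla u|\leq L\}$. By the Cauchy--Schwarz inequality,
$$\int_Q|\nabla\phi_L|\,dx\leq C\,(L^{\mu-2}V_L)^{1/2}.$$
By the coarea formula, there is $t\in(0,1)$ such that $E_L:=\{x\in Q:\phi_L(x)>t\}$ satisfies
$$P(E_L,Q)\leq C\,(L^{\mu-2}V_L)^{1/2},\qquad|E_L|\leq V_L .$$
The set $E_L$ contains $Q\cap\{|\nabla u|\geq2L\}$, so it has density one at each point of $\Sigma_\infty\cap Q$. For large $L$, Lemma \ref{l.content} applies and gives
$$\cH^{n-s}_\infty(\Sigma_\infty\cap Q)\leq C\,L^{(\mu-2)s/2}\,V_L^{1-s/2}.$$
For $s=2/(\mu-1)$ we have $(\mu-2)s/2=1-s/2$. So the right side equals $C(LV_L)^{1-s/2}$, which tends to zero by \eqref{e.two}. Countably many such cubes $Q$ cover $\Omega$.
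\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
By Proposition \ref{p.reduction}, $\Sigma(u)\subset\Sigma_0\cup\Sigma_\infty$. The set $\Sigma_0$ is $\cH^{n-s}$-null because $n-s>n-2$, and $\Sigma_\infty$ is $\cH^{n-s}$-null by Theorem \ref{t.infty}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
If $\mu\leq3$, then $F$ is $3$-elliptic. By Theorem \ref{t.infty} with $s=1$, the set $\Sigma_0\cup\Sigma_\infty$ is $\cH^{n-1}$-null. Outside this set, \eqref{e.AG} gives $r^{-n}|D^su|(B_r(x))\to0$. But this ratio tends to infinity at $|D^su|$-almost every point, by the Besicovitch differentiation theorem. So $D^su$ is concentrated on an $\cH^{n-1}$-null set, and it vanishes by (F1).
\end{proof}

\subsection{Exponents below the threshold}\label{ss.small}

We now justify Remark \ref{r.small}. To reach codimensions $s>1$, we replace the perimeter by the Dirichlet integral. The next lemma is a form of the classical comparison between capacity and content. Related estimates were used by Jiang and Lin \cite{JL} for zero sets of Sobolev functions.

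\begin{lemma}\label{l.content2}
Let $1<s<2$, let $Q_0$ be an open cube, and let $\phi\in W^{1,2}(Q_0)$ with $0\leq\phi\leq1$. Let $X$ be the set of points of $Q_0$ where $\phi$ has approximate limit $1$. If $r$ is the side length of some dyadic subcube of $Q_0$, then
$$\cH^{n-s}_\infty(X)\leq C(n,s)\Big(r^{-s}\int_{Q_0}\phi\,dx+r^{2-s}\int_{Q_0}|\nabla\phi|^2\,dx\Big).$$
\end{lemma}

\begin{proof}
Fix a small $\kappa=\kappa(n,s)>0$. Call a dyadic cube $Q$ of side $\rho\leq r$ \emph{steep} if
$$\rho^{2-n}\int_Q|\nabla\phi|^2\,dx\geq\kappa\,(\rho/r)^{2-s}.$$
Suppose that $x\in X$ lies in no steep cube, and consider the dyadic cubes of sides $2^{-j}r$ containing $x$. By Poincar\'e's inequality, the means of $\phi$ on two consecutive ones differ by at most $C\sqrt\kappa\,2^{-j(1-s/2)}$. The sum of these differences is less than $1/2$ if $\kappa$ is small, and the means tend to $1$. So the mean on the cube of side $r$ exceeds $1/2$.

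There are at most $2r^{-n}\int\phi$ cubes of side $r$ with this property. The maximal steep cubes are disjoint, so their sides satisfy $\sum\rho^{n-s}\leq\kappa^{-1}r^{2-s}\int|\nabla\phi|^2$. The two families together cover $X$.
\end{proof}

Let $2<\mu<3$, $s=2/(\mu-1)$ and $\delta>0$. Apply the lemma to $\phi_L$, for large $L$, with $r$ between $\frac12\delta L^{-1/s}$ and $\delta L^{-1/s}$. Since $(2-s)/s=\mu-2$, the estimates \eqref{e.two} give
$$\cH^{n-s}_\infty(\Sigma_\infty\cap Q)\leq C\big(\delta^{-s}LV_L+\delta^{2-s}\big).$$
Letting $L\to\infty$ and then $\delta\to0$, we get $\cH^{n-s}(\Sigma_\infty)=0$. By Proposition \ref{p.reduction}, $\cH^{n-s}(\Sigma(u))=0$.

\section{Singular minimizers beyond the threshold}\label{s.examples}

This section proves Theorem \ref{t.C}. The function $f$ is convex, with $f'(0)=0$ and $f'$ bounded. After multiplying $F$ by a constant, we may assume that $f'(t)\to1$ as $t\to\infty$, so that $F^\infty(z)=|z|$.

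It suffices to treat $N=1$. Indeed, discarding all components of a competitor except the first does not increase its energy. So if $u$ is a scalar local minimizer, then $(u,0,\dots,0)$ is a local minimizer too. We set
$$\theta:=1-\frac2{\mu-1}\in(0,1).$$

\subsection{A barrier with infinite slope}

On $W:=\{(t,y):0<t<3,\ |y|<1\}$, consider
$$\beta(t,y):=H\Big(\frac{t}{\cos y}\Big)^{\theta},\qquad\tau:=f'(|\nabla\beta|)\frac{\nabla\beta}{|\nabla\beta|},$$
where $H$ is a large constant. Note that $Ht^\theta\leq\beta\leq2Ht^\theta$ and $\beta\in W^{1,1}(W)$.

\begin{lemma}\label{l.barrier}
If $H$ is large enough, then $\tau$ is Lipschitz on $W$, it tends to $(1,0)$ as $t\to0$, and $\dv\tau>0$ on $W$.
\end{lemma}

\begin{proof}
Let $p:=t\tan y$, which is bounded on $W$. Then
$$\mathbf n:=\frac{\nabla\beta}{|\nabla\beta|}=\frac{(1,p)}{\sqrt{1+p^2}},\qquad|\nabla\beta|=H\theta\,t^{\theta-1}(\cos y)^{-\theta}\sqrt{1+p^2}.$$
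The field $\mathbf n$ is smooth on $\overline W$ and equals $(1,0)$ for $t=0$. Moreover,
$$\dv\mathbf n=\frac{\partial_yp-p\,\partial_tp}{(1+p^2)^{3/2}}=\frac{t}{(1+p^2)^{3/2}}\geq ct .$$
For large $H$ we have $|\nabla\beta|\geq H\theta t^{\theta-1}\geq1$. We also have $\big|\nabla|\nabla\beta|\big|\leq CHt^{\theta-2}$, with $C$ independent of $H$. The bound on $f''$ and the identity $(1-\theta)(\mu-1)=2$ give
$$\big|\nabla\big(f'(|\nabla\beta|)\big)\big|\leq CH^{1-\mu}\,t^{(1-\theta)\mu+\theta-2}=CH^{1-\mu}\,t .$$
Hence $\tau$ is Lipschitz, and
$$\dv\tau\geq\big(cf'(1)-CH^{1-\mu}\big)\,t>0$$
for large $H$. Finally, $|\nabla\beta|\to\infty$ as $t\to0$, so $\tau\to(1,0)$.
\end{proof}

We fix such an $H$ from now on.

\subsection{The boundary values}

Let $\ell_k:=\big(2^{-k}(k+1)^{-2}\big)^{1/\theta}$, so that $\ell_0=1$ and $\ell_{k+1}<\ell_k/2$. Start from $[0,1]$. At step $k$, replace each interval of length $\ell_k$ by the two closed intervals of length $\ell_{k+1}$ at its ends. We call all these intervals \emph{basic}. The limit is a Cantor set $\cC$ of Lebesgue measure zero. Let $\nu_0$ be the probability measure on $\cC$ giving mass $2^{-k}$ to each basic interval of length $\ell_k$.

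An interval of length $\rho\in[\ell_{k+1},\ell_k)$ meets at most two basic intervals of length $\ell_k$. So its $\nu_0$-measure is at most $4(k+2)^2\rho^\theta\leq C_\varepsilon\rho^{\theta-\varepsilon}$, for each $\varepsilon>0$. The mass distribution principle, applied to $\nu_0\otimes\cL^{n-1}$, gives
\begin{equation}\label{e.dimC}
\HD\big(\cC\times(-\tfrac12,\tfrac12)^{n-1}\big)\geq n-1+\theta=n-\frac2{\mu-1}.
\end{equation}

The bounded gaps $G$ of $\cC$ satisfy $\sum_G|G|^\theta\leq\sum_k2^k\ell_k^\theta<\infty$. Therefore $\dist(\cdot,\cC)^{\theta-1}$ is locally integrable. Let $\nu:=\nu_0+\delta_0$, and define on $(-2,3)$ the bounded increasing function
$$g(a):=2H\theta\int_0^a\dist(t,\cC)^{\theta-1}\,dt+\nu\big((-\infty,a]\big).$$
For $\gamma\in\cC$ we have $\dist(t,\cC)\leq|t-\gamma|$. Hence
\begin{equation}\label{e.steep}
\begin{aligned}
g(a)&\geq g(\gamma^+)+2H(a-\gamma)^\theta&&\text{for }a>\gamma,\\
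g(a)&\leq g(\gamma^-)-2H(\gamma-a)^\theta&&\text{for }a<\gamma,
\end{aligned}
\end{equation}
where $g(\gamma^\pm)$ denote the one-sided limits.

\subsection{The minimizer}

Consider the boxes
$$R:=(-1,2)\times(-\tfrac12,\tfrac12)^{n-1}\ \Subset\ R':=(-2,3)\times(-1,1)^{n-1},$$
and write $\cF(v)$ for $\cF(v,R')$. For $v,w\in BV(R')$,
\begin{equation}\label{e.lattice}
\cF(\max\{v,w\})+\cF(\min\{v,w\})\leq\cF(v)+\cF(w).
\end{equation}
Indeed, equality holds for Sobolev functions, and the general case follows from (F4).

By \eqref{e.growth}, compactness in $BV$ and (F4), $\cF$ has a minimizer $u$ among the functions in $BV(R')$ that equal $g(x_1)$ almost everywhere on $R'\setminus R$. It is a local minimizer in $R$. Constants minimize $\cF$, so \eqref{e.lattice} shows that truncation does not increase the energy. We may therefore assume that $|u|\leq M:=\sup|g|$.

\begin{lemma}\label{l.compare}
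For each $\gamma\in\cC$, we have almost everywhere in $R'$
\begin{align*}
u(x)&\geq g(\gamma^+)+H(x_1-\gamma)^\theta&&\text{if }x_1>\gamma,\\
u(x)&\leq g(\gamma^-)-H(\gamma-x_1)^\theta&&\text{if }x_1<\gamma .
\end{align*}
\end{lemma}

\begin{proof}
We prove the first inequality. The second follows by the same argument applied to $-u(1-x_1,x_2,\dots,x_n)$. Define on $R'$
$$b(x):=\begin{cases}g(\gamma^+)+\beta(x_1-\gamma,x_2)&\text{if }x_1>\gamma,\\-M&\text{if }x_1\leq\gamma,\end{cases}$$
and
$$\sigma(x):=\begin{cases}DF(\nabla b(x))&\text{if }x_1>\gamma,\\e_1&\text{if }x_1\leq\gamma .\end{cases}$$
Then $b\in BV(R')$. The measure $D^sb$ is carried by $\{x_1=\gamma\}$, and $D^sb=e_1|D^sb|$. By Lemma \ref{l.barrier}, $\sigma$ is Lipschitz, $|\sigma|\leq1$, and $\dv\sigma>0$ on $\{x_1>\gamma\}$.

Let $\varphi:=(b-u)_+$. It vanishes on $\{x_1<\gamma\}$ because $u\geq-M$. It vanishes on $R'\setminus R$ because $b\leq g(x_1)$, by \eqref{e.steep}. Thus $\max\{u,b\}=u+\varphi$ is admissible, and $\cF(u)\leq\cF(\max\{u,b\})$. Since $\min\{u,b\}=b-\varphi$, inequality \eqref{e.lattice} gives
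\begin{equation}\label{e.sub}
\cF(b-\varphi)\leq\cF(b).
\end{equation}

On the other hand,
$$F(\nabla b-\nabla\varphi)\geq F(\nabla b)-\sigma\cdot\nabla\varphi$$
almost everywhere. This holds by convexity for $x_1>\gamma$, and because $\nabla\varphi=0$ for $x_1<\gamma$. For the singular parts,
$$|D^sb-D^s\varphi|(R')\geq\int\sigma\cdot d(D^sb-D^s\varphi)=|D^sb|(R')-\int\sigma\cdot dD^s\varphi .$$
We add these inequalities and integrate by parts, using that $\varphi$ has compact support in $R'$:
$$\cF(b-\varphi)\geq\cF(b)-\int\sigma\cdot dD\varphi=\cF(b)+\int\varphi\,\dv\sigma\,dx .$$
Together with \eqref{e.sub}, this forces $\varphi=0$. So $u\geq b$, and the claim follows from $\beta\geq Ht^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.C}]
Let $\gamma\in\cC$. By Lemma \ref{l.compare},
$$u(x)-u(\bar x)\geq H(x_1-\gamma)^\theta$$
for almost all $x,\bar x$ with $\bar x_1<\gamma<x_1$. Since $\theta<1$, the function $u$ is not Lipschitz near any point of $\{x_1=\gamma\}$. So the singular set of $u|_R$ contains $\cC\times(-\frac12,\frac12)^{n-1}$. By \eqref{e.dimC} and Theorem \ref{t.B}, its dimension is exactly $n-2/(\mu-1)$.

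It remains to find the jump and Cantor parts. For almost every $x'\in(-\frac12,\frac12)^{n-1}$, the slice $w:=u(\cdot,x')$ is of bounded variation and satisfies the inequalities of Lemma \ref{l.compare} for all the countably many endpoints $\gamma$ of basic intervals. At these points,
$$w(\gamma^+)\geq g(\gamma^+)\qquad\text{and}\qquad w(\gamma^-)\leq g(\gamma^-).$$
Hence $Dw(J)\geq Dg(J)$ for each basic interval $J$, and $Dw(G)\leq Dg(G)$ for each bounded open gap $G$. Subtracting all the gaps contained in $J$, we get
$$Dw(\cC\cap J)\geq Dg(\cC\cap J)=\nu(J).$$
Each relatively open subset of $\cC$ is a countable disjoint union of sets $\cC\cap J$. By regularity of measures, the restriction of $Dw$ to $\cC$ is at least $\nu=\nu_0+\delta_0$. As $\nu_0$ is singular and has no atoms, $Dw$ has a non-zero jump part and a non-zero Cantor part. The total variations of the jump and Cantor parts of $D_1u$ are the integrals over $x'$ of those of the slices \cite[Theorem 3.108]{AFP}. So both are non-zero in $R$.
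\end{proof}

\appendix

\section{Symmetric gradients}\label{a.BD}

Let $F$ be a $C^2$ function on the symmetric $n\times n$ matrices that satisfies \eqref{e.growth} and \eqref{e.elliptic}. The space $BD_{\loc}(\Omega)$ consists of the fields $u\in L^1_{\loc}(\Omega;\R^n)$ for which $Eu:=(Du+Du^T)/2$ is a Radon measure. We write $Eu=\mathcal Eu\,\cL^n+E^su$. The energy and its local minimizers are defined as before, with $Eu$ in place of $Du$.

\begin{theorem}\label{t.BD}
Let $u\in BD_{\loc}(\Omega)$ be a local minimizer. If $\mu\leq3$, then $E^su=0$. If $\mu>2$, then $\cH^{n-2/(\mu-1)}(\Sigma(u))=0$.
\end{theorem}

We use three known facts, which replace (F1), \eqref{e.SP} and Theorem \ref{t.AG}.
\begin{itemize}
\item The measure $|Eu|$ vanishes on $\cH^{n-1}$-null sets \cite{ACD}.
\item For each ball $B\Subset\Omega$ and each symmetric matrix $z$, there is an affine map $\ell$ with $\mathcal E\ell=z$ and $\|u-\ell\|_{L^{n/(n-1)}(B)}\leq C|Eu-z\,\cL^n|(B)$ \cite{Te}.
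\item If $u$ is a local minimizer and $r^{-n}|Eu-z\,\cL^n|(B_r(x_0))\to0$, then $u$ is $C^{1,\alpha}$ near $x_0$ for all $\alpha<1$ \cite{Gm}.
\end{itemize}
The only step that needs a new argument is Lemma \ref{l.inner}, because $u\circ\Phi_t$ need not belong to $BD_{\loc}$.

\begin{lemma}\label{l.innerBD}
Lemma \ref{l.inner} holds with $\mathcal Eu$ in place of $\nabla u$.
\end{lemma}

\begin{proof}
Keep $\eta$, $U$, $\Phi_t$ and $A_t$ as in the proof of Lemma \ref{l.inner}. For a measure $m$ with values in the symmetric matrices, let $\cF[m]$ be its energy in $U$, so that the energy of $u$ is $\cF[Eu]$. Put $u_e:=u\cdot e$, and pull $u$ back as a differential form:
$$u_t:=(D\Phi_t)^T\,(u\circ\Phi_t).$$
Then
$$Eu_t=m_t+t\,(u_e\circ\Phi_t)\,D^2\eta\,\cL^n,$$
where $m_t$ is the push-forward of $(\det A_t)^{-1}A_t^T(Eu)A_t$ by $\Phi_t^{-1}$. As before, this is the chain rule for smooth $u$, and it extends by mollification. The proof of \eqref{e.second}, applied to $G(t)=F(A_t^TzA_t)/\det A_t$, gives
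\begin{equation}\label{e.secondBD}
\cF[m_t]+\cF[m_{-t}]\leq2\cF[Eu]+Ct^2 .
\end{equation}

The derivative $\partial_eu_e=e\cdot(Eu)e$ is a measure, and $\Phi_t$ moves points only in the direction $e$. Hence
$$\|u_e\circ\Phi_t-u_e\circ\Phi_{-t}\|_{L^1(U)}\leq C|t|\,|Eu|(U).$$
So the symmetric gradient of the competitor $(u_t+u_{-t})/2$ differs from $(m_t+m_{-t})/2$ by a function of $L^1$ norm at most $Ct^2$. On $Q$, the measures $m_{\pm t}$ are translates of $Eu$. Since $F$ is Lipschitz, minimality gives
\begin{align*}
\cF[Eu]&\leq\cF\Big[\frac{m_t+m_{-t}}2\Big]+Ct^2\\
&\leq\frac{\cF[m_t]+\cF[m_{-t}]}2-\int_Q\Delta\big(\mathcal Eu(x+te),\mathcal Eu(x-te)\big)\,dx+Ct^2 .
\end{align*}
We conclude by \eqref{e.secondBD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.BD}]
Replace $\nabla u$ by $\mathcal Eu$ and $Du$ by $Eu$ throughout Sections \ref{s.prelim} and \ref{s.dim}. Proposition \ref{p.trunc} follows from Lemmas \ref{l.defect} and \ref{l.innerBD}. In the proof of Proposition \ref{p.criterion}, the term $(u-\ell)\otimes\nabla\eta$ becomes its symmetric part, and \eqref{e.SP} becomes the second fact above. The remaining arguments use only these two propositions, the local integrability of $\mathcal Eu$, and the first and third facts above. They apply without change.
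\end{proof}

\end{document}
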